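\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{theoremm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{definition}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\M}{\mathbf M}
\newcommand{\K}{\mathcal K}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\CC}{\mathcal C}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Diff}{\mathrm{Diff}^\infty(\M)}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1:}}

\begin{document}

\title{Rigidity of $u$-Gibbs measures for $C^\infty$ diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that among the $C^\infty$ diffeomorphisms of a closed manifold which have a strong unstable bundle, there is an open and dense set for which every $u$-Gibbs measure is an SRB measure. There is no restriction on the dimension or on the center dynamics, and zero exponents are allowed. In particular, an open and dense set of transitive Anosov diffeomorphisms, in any dimension, has a unique $u$-Gibbs measure.

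We first show that a $u$-Gibbs measure which is not SRB has an invariant subbundle which is smooth along strong unstable leaves, misses an unstable direction, and does not expand volume. This uses entropy and auxiliary polynomials. We then exclude such subbundles by an open and dense condition.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction, main results, and key steps of proof}

\subsection{Introduction}

A diffeomorphism $f$ of a closed Riemannian manifold $\M$ usually preserves no volume, and one looks for the invariant measures which retain as much of the volume as possible. These are the {\em SRB measures}, whose conditionals on unstable manifolds are absolutely continuous. An ergodic hyperbolic SRB measure describes the statistics of a set of orbits of positive volume.

The natural way to look for one is to iterate the volume of an expanding disk. A {\em strong unstable bundle} is a uniformly expanded bundle $E^{uu}\neq 0$ in a dominated splitting $T\M=E^{uu}\oplus E'$. For disks tangent to $E^{uu}$, Pesin and Sinai \cite{PS} showed that the limits are {\em $u$-Gibbs measures}: they are absolutely continuous along strong unstable leaves. Ben Ovadia and Burguet \cite{BB} removed all uniformity from this construction for $C^\infty$ maps, and obtained {\em generalized $u$-Gibbs measures} from positive exponents on a set of positive volume.

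In both constructions the limit is only known to be smooth along the disks, while it may have other positive exponents. It can indeed be singular in those directions. If $A_1,A_2$ are hyperbolic automorphisms of $\mathbb T^2$ and $A_1$ expands faster, then $\mathrm{Leb}\times\nu$ is $u$-Gibbs for $A_1\times A_2$, for every $A_2$-invariant $\nu$. Accordingly, the SRB measures of \cite{BB} are obtained when no other positive exponent is present, and the general situation is the subject of a rigidity conjecture there. The basic question already arises for classical $u$-Gibbs measures.

\medskip
\noindent\textbf{Question.} {\em Apart from degenerate systems, is every $u$-Gibbs measure an SRB measure?}
\medskip

Gogolev, Maimon and Kolmogorov \cite{GMK} conjectured that the $u$-Gibbs measure is unique near a certain automorphism of $\mathbb T^3$. Much of the progress since then rests on the exponential drift and factorization methods of \cite{EM,EL}. Katz \cite{Ka} proved the SRB property for a one-dimensional expanding center, under a quantitative non-integrability condition (QNI). In dimension three, Eskin, Potrie and Zhang \cite{EPZ} showed that the failure of QNI forces joint integrability to all orders. See \cite{ALOS,LXZ,TZ2} for other results in dimension three, \cite{COP} for skew products on $\mathbb T^4$, and \cite{ACW} for the topological counterpart. In any dimension, Brown, Eskin, Filip and Rodriguez Hertz \cite{BEFR} derive extra invariance from QNI, and Elliott Smith has announced a partial extension of \cite{EPZ}. However, QNI is a condition on the unknown measure. To answer the question one has to control all $u$-Gibbs measures at once, with no lower bound on their positive exponents or on the gaps between them.

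In this paper we answer the question for an open and dense set of $C^\infty$ diffeomorphisms of any closed manifold.

\subsection{Main results}

Let $d=\dim\M$, and endow $\Diff$ with the $C^\infty$ topology.

\subsubsection{$u$-Gibbs measures are SRB}

\begin{theoremm}[Main Theorem]\label{main}
There is an open and dense set $\mathcal U\subset\Diff$ such that for every $f\in\mathcal U$ and every strong unstable bundle of $f$, every $u$-Gibbs measure is an SRB measure.
\end{theoremm}

On every strong unstable leaf, the empirical measures of Lebesgue almost every point accumulate only on $u$-Gibbs measures \cite[\S 11.2]{BDV}. A transitive Anosov diffeomorphism has a unique SRB measure, which is fully supported. Hence:

\begin{cor}
Let $f\in\mathcal U$, and let $W$ be any strong unstable leaf of $f$.
\begin{enumerate}
\item For Lebesgue a.e.\ $x\in W$, every limit of $\frac1n\sum_{j<n}\delta_{f^jx}$ is an SRB measure.
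\item If $f$ is a transitive Anosov diffeomorphism, then its SRB measure is its only $u$-Gibbs measure, a.e.\ point of $W$ lies in its basin, and $\bigcup_{n\ge0}f^nW$ is dense.
\end{enumerate}
\end{cor}

\subsubsection{The obstruction to the SRB property}

Let $\mu$ be ergodic, with distinct Lyapunov exponents $\lambda_1>\lambda_2>\dots$ and Oseledets spaces $E^j$. Let $E^u$ and $E^{cs}$ be the sums of the $E^j$ with $\lambda_j>0$ and with $\lambda_j\le0$. If $\lambda_i>0$, let $W^i\subset W^u$ be the Pesin manifold tangent to $E^1\oplus\dots\oplus E^i$. For an invariant measurable subbundle $U$, let $\Lambda(U)$ be the sum of the exponents on $U$, with multiplicity. We say that $U$ is {\em smooth along $W^i$} if for $\mu$-a.e.\ $x$ it coincides, Lebesgue a.e.\ on $W^i(x)$, with a $C^\infty$ subbundle of $T\M|_{W^i(x)}$.

\begin{theoremm}\label{obstruction}
Let $f\in\Diff$, and let $\mu$ be an ergodic measure with absolutely continuous conditionals along $W^i$, for some $i$ with $\lambda_i>0$. If $\mu$ is not SRB, then there is an invariant subbundle $U$, smooth along $W^i$, such that
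$$E^1\oplus\dots\oplus E^i\subset U,\qquad E^u\not\subset U,\qquad \Lambda(U)\le 0 .$$
\end{theoremm}

\noindent\textbf{Remark:}
\begin{enumerate}
\item No domination is assumed, so the theorem applies to the non-uniform $u$-Gibbs measures of \cite{BB}. The proof shows that $\mu$ is a generalized $u$-Gibbs measure over disks tangent to $U\cap E^u$. We do not treat generalized $u$-Gibbs measures which are not $u$-Gibbs.
\item In dimension three $U=E^1\oplus E^3$, and the statement follows from \cite{Ka,EPZ}.
\item The inequality $\Lambda(U)\le0$ is what makes openness possible. It forces $U$ to contain a direction which contracts at a definite rate, however close to zero the missing positive exponent is.
\end{enumerate}

\subsubsection{Absence of the obstruction}

Let $\mathrm{PH}^{k_0}\subset\Diff$ be the open set of diffeomorphisms with a strong unstable bundle of dimension $k_0$. Let $\Lambda_p(\mu)$ be the sum of the $p$ largest exponents of $\mu$, with multiplicity.

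\begin{theoremm}\label{robust}
For every $\chi>0$ there is an open and dense set $\mathcal U_\chi\subset \mathrm{PH}^{k_0}$ with the following property. If $f\in\mathcal U_\chi$, if $\mu$ is an ergodic $u$-Gibbs measure, and if $U$ is an invariant subbundle of dimension $p$ which is smooth along strong unstable leaves, then $\Lambda(U)>\Lambda_p(\mu)-\chi$.
\end{theoremm}

\begin{proof}[Proof of Theorem \ref{main} assuming Theorems \ref{obstruction} and \ref{robust}]
Let $\mathcal U^{k_0}$ be the set of $f\in\mathrm{PH}^{k_0}$ such that, for some $c>0$, $E^{uu}$ expands at a uniform rate larger than $c$ and $f\in\mathcal U_{c/d}$. It is open and dense in $\mathrm{PH}^{k_0}$. Suppose that such an $f$ has an ergodic $u$-Gibbs measure which is not SRB. The bundle $U$ of Theorem \ref{obstruction} carries an exponent larger than $c$, hence one smaller than $-c/d$. Exchanging the latter with a positive exponent missing from $U$ gives $\Lambda(U)<\Lambda_p(\mu)-c/d$, a contradiction. Ergodic components of $u$-Gibbs measures are $u$-Gibbs \cite[\S 11.2]{BDV}, so we may take $\mathcal U=\bigcap_{k_0}\big(\mathcal U^{k_0}\cup(\Diff\setminus\overline{\mathrm{PH}^{k_0}})\big)$.
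\end{proof}

\subsection{Key steps of proof}

\begin{enumerate}
\item \textbf{A homogeneous lamination (\S\ref{sec:lam}):} We enlarge $W^i$ to a lamination $\K\subsetneq W^u$ by orbits of a unipotent group, such that a certain leafwise measure, viewed from $x$, determines the leaf of $x$. The linearization of unstable manifolds and the use of unipotent groups come from \cite{EM,EL,BEFR}. Deriving invariance from coincidences of leafwise measures goes back to \cite{KSp}.

\item \textbf{Entropy of long leaves (\S\ref{sec:ent}):} A long leaf of $\K$ consists of exponentially many plaques. They all carry the same leafwise measure, up to a linear map of subexponential size. We deduce that the future of a point is almost independent of its plaque. This replaces the drift argument, and is an analogue of Hochman's theorem on self-similar measures \cite{Ho}.

\item \textbf{Flatness of long leaves (\S\ref{sec:flat}):} The plaques therefore form grids with center-stable disks. An auxiliary polynomial, in the spirit of \cite{BoP}, shows that a definite part of the long leaf is very close to few submanifolds tangent to $T\K\oplus E^{cs}$.

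\item \textbf{The invariant subbundle (\S\ref{sec:U}):} The tangent spaces of these submanifolds lie asymptotically in a smooth bundle $U$. They must carry the entropy of the past, and a Ruelle-type count gives $\Lambda(U)\le0$.

\item \textbf{Perturbation (\S\ref{sec:pert}):} A smooth invariant subbundle obeys a priori bounds, so it is detected at one finite scale by a polynomial field. Polynomial fields are few, and a random perturbation destroys all of them. This is inspired by the templates of \cite{TZ,EPZ} and the transversality arguments of \cite{Ts}.
\end{enumerate}

\section{Setup and definitions}

Until the end of \S\ref{sec:U}, we fix $f,\mu,i$ as in Theorem \ref{obstruction}, with $\mu$ not SRB. We use Pesin theory as in \cite{BP}, and discard null sets without comment. The letter $x$ denotes a random point with law $\mu$, and a partition is identified with the atom containing $x$. We write $P_a^b=\bigvee_{a\le j<b}f^{-j}P$.

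\subsection{Partitions and entropy}

By \cite{LY} there is a measurable partition $\xi$ such that $\xi(x)$ is a bounded neighborhood of $x$ in $W^u(x)$, the partitions $\xi_n:=f^{-n}\xi$ increase to the partition into points, the sets $\xi_{-n}(x)$ exhaust $W^u(x)$, and $H(\xi_1|\xi)=h:=h_\mu(f)$.

\begin{definition}
A measurable partition $\alpha\ge\xi$ is {\em admissible} if $f^{-1}\alpha=\alpha\vee\xi_1$. We set $\alpha_n=f^{-n}\alpha$ and $h(\alpha)=H(\xi_1|\alpha)$, so that $H(\xi_n|\alpha)=nh(\alpha)$. The {\em $\alpha$-leaf} of $x$ is $\bigcup_n\alpha_{-n}(x)$.
\end{definition}

The conditionals on the atoms $\alpha_{-n}(x)$ are the normalized restrictions of a Radon measure $\mu_x^\alpha$ on $W^u(x)$, the {\em leafwise measure}, which is defined up to a scalar. Let $\zeta$ be the admissible partition $\zeta(x)=\xi(x)\cap W^i(x)$. Then $\mu^\zeta_x$ has a positive continuous density on $W^i(x)$, given by the usual product of Jacobians (\cite[Corollary 6.1.4]{LY}, whose proof applies to $W^i$).

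We write $I$ for mutual information, and use three standard facts.
\begin{enumerate}
\item[(I1)] If $Y_n\to Y$ in probability in a separable metric space, then $\limsup H(\xi_1|\alpha,Y_n)\le H(\xi_1|\alpha,Y)$.
\item[(I2)] If an event has probability at most $e^{-a}$ when $X,Y$ are coupled independently given $Z$, then its true probability is at most $(I(X;Y|Z)+\log2)/a$.
\item[(I3)] If $Y_1,\dots,Y_R$ are independent given $(X,Z)$, then $I((Y_j)_j;X|Z)\le\sum_j I(Y_j;X|Z)$.
\end{enumerate}

\subsection{Bundles which are constant along leaves}

An {\em $\alpha$-bundle} is a measurable family of finite-dimensional spaces $\V_x$ and isomorphisms $f_*:\V_x\to\V_{fx}$, both depending only on the $\alpha$-leaf of $x$. We trivialize it $\alpha$-measurably, and add to $\mathbb P\V_x$ an isolated point $\partial$ with $f_*\partial=\partial$. Measures on $\mathbb P\V$ with marginal $\mu$ are tested against bounded functions which are measurable in $x$ and continuous on fibers. They form a compact set.

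\begin{lemma}\label{ustate}
Let $\V$ be an $\alpha$-bundle. Suppose that for a sequence of $n\to\infty$ we are given random variables $Z$ and $\ell_t\in\mathbb P\V_{f^tx}$, $0\le t<n$, such that $I(Z;x|\alpha)=o(n)$, each $\ell_t$ is a function of $(\alpha_t,Z)$, and $\ell_{t+1}=f_*\ell_t$ for all but at most one $t$. Let $\widehat\mu$ be a limit of the laws of $(f^tx,\ell_t)$, with $t$ uniform. Then:
\begin{enumerate}
\item $\widehat\mu$ is invariant, and under $\widehat\mu$ the variables $x$ and $\ell$ are independent given $\alpha$;
\item if $X\subset\mathbb P\V$ is invariant, then for $\widehat\mu$-a.e.\ $(x,\ell)\in X$ we have $(y,\ell)\in X$ for $\mu_x^\alpha$-a.e.\ $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Invariance is clear. For fixed $m$, the chain rule gives
$$\sum_{t<n}I(\ell_t;\alpha_{t+m}|\alpha_t)\le\sum_{t<n}I(Z;\alpha_{t+m}|\alpha_t)\le m\,I(Z;x|\alpha)=o(n).$$
By Pinsker's inequality, $\int(\varphi-\mathbb E(\varphi|\alpha))\,\psi(\alpha(x),\ell)\,d\widehat\mu=0$ for every bounded $\alpha_m$-measurable $\varphi$ and every test function $\psi$. This proves (1). The partition $\alpha\vee\ell$ is increasing and generating, so it measures every invariant set. By (1) its conditionals are those of $\alpha$. Applying this along the backward orbit gives (2).
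\end{proof}

The next lemma is a form of Ledrappier's invariance principle \cite{Le}.

\begin{lemma}\label{IP}
Let $\V$ be a log-integrable $\xi$-bundle whose Oseledets spaces depend only on the unstable leaf. Then every invariant subbundle $F\subset\V$ depends only on the unstable leaf.
\end{lemma}

\begin{proof}
Intersecting with an Oseledets space and taking an exterior power, we may assume that $\V$ has one exponent and $F$ is a line. Let $Z$ be a discretization of $F(x)$ at scale $e^{-\epsilon_nn}$, and $\ell_t=f_*^tZ$. If $\epsilon_n\to0$ slowly, then $H(Z)=o(n)$ and $\widehat\mu$ is the law of $(x,F(x))$. By Lemma \ref{ustate}, $F$ is constant on leaves.
\end{proof}

\subsection{Polynomials on unstable manifolds}

Give weight $\lambda_j$ to the linear coordinates on $E^j$. By the normal form theorem \cite[Theorem 2.5]{KS}, there are $C^\infty$ diffeomorphisms $\mathcal H_x:(W^u(x),x)\to(E^u(x),0)$, tangent to the identity and measurable in $x$, such that $\mathcal H_{fx}f\mathcal H_x^{-1}$ and $\mathcal H_y\mathcal H_x^{-1}$, $y\in W^u(x)$, are polynomial maps which preserve the weighted degree. In these coordinates $W^i(x)$ is $E^1\oplus\dots\oplus E^i$.

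Thus the polynomials of weighted degree at most $\lambda_1$ on $W^u(x)$ form a $\xi$-bundle $\mathcal P$. We use a $\xi$-measurable Euclidean norm on $\mathcal P_x$ which is uniformly equivalent to $\sup_{\xi(x)}|\cdot|$. Then $\|f_*\|$ is bounded. The function $\log|\det f_*|$ is bounded above and cohomologous to a bounded function (compare with the norm of jets at $x$), so it is integrable. Hence $\mathcal P$ is log-integrable.

\section{A homogeneous lamination}\label{sec:lam}

\subsection{Frames}

Let $\mathcal A=\mathcal P^*$. Evaluation is a proper equivariant embedding $\iota:W^u(x)\to\mathcal A_x$. The sum $\mathcal A^{\ge w}$ of the Oseledets spaces with exponent at least $w$ is the annihilator of the polynomials of degree less than $w$, so it depends only on the leaf. Let $V=\bigoplus_wV^w$, $V^w=\mathcal A^{\ge w}/\mathcal A^{>w}$, be the graded $\xi$-bundle. The Oseledets splitting at $x$ is an isomorphism $\sigma_x:V_x\to\mathcal A_x$, which does depend on $x$. The evaluations have a common class $o\in V^0$, and $\sigma_xo=\iota(x)$.

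Let $N$ be the unipotent group of all $g\in GL(V)$ with $(g-1)V^w\subset V^{>w}$ for all $w$. The dynamics acts on $N$ by conjugation, with positive exponents. For $y\in W^u(x)$ set
$$g(x,y)=\sigma_x^{-1}\sigma_y\in N,\qquad\text{so that}\qquad g(x,y)o=\sigma_x^{-1}\iota(y).$$
Recall that the connected subgroups of $N$ are exactly its algebraic subgroups, that they are unimodular, and that their orbits are closed.

\begin{definition}
An {\em invariant subgroup} is an equivariant measurable family of connected subgroups $J_x\subset N_x$. By Lemma \ref{IP} it depends only on the leaf, so
$$\xi^J(x):=\{y\in\xi(x):g(x,y)\in J\}$$
defines an admissible partition. Let $\mu_x^J$ be its leafwise measure, and $J_o$ the stabilizer of $o$ in $J$. We call $J$ {\em Haar} if $\sigma_x^{-1}\iota$ sends $\mu^J_x$ to the $J$-invariant measure on the orbit $Jo$.
\end{definition}

\begin{lemma}
There is a Haar subgroup $J$ with $\xi^J=\zeta$.
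\end{lemma}

\begin{proof}
The set $\Gamma_x=\sigma_x^{-1}\iota(W^i(x))$ is cut out by polynomials of bounded degree. Those which vanish on it form an invariant subbundle, so by Lemma \ref{IP} the set $\Gamma=\Gamma_x$ depends only on the unstable leaf. Let $J$ be its stabilizer in $N$. Then $g(x,y)\in J$ if and only if $y\in W^i(x)$, so $\xi^J=\zeta$. The closed orbit $Jo$ has full measure in $\Gamma$, so it equals $\Gamma$. The density $\rho_x$ of $\mu_x^\zeta$ with respect to the $J$-invariant measure, normalized by $\rho_x(x)=1$, is continuous and satisfies $\rho_x(y)=\rho_{f^{-n}x}(f^{-n}y)$. By recurrence $\rho_x\equiv1$.
\end{proof}

Among the Haar subgroups $K$ with $\xi^K\le\zeta$, consider those for which $k:=\dim Ko$ is maximal, and fix one of them of minimal dimension. Set
$$\eta=\xi^K,\qquad \K(x)=\iota^{-1}(\sigma_xKo).$$
Then $\K(x)\supset W^i(x)$ is an equivariant family of smooth $k$-dimensional submanifolds of $W^u(x)$, and $\mu^\eta_x$ is a smooth volume on $\K(x)$. Since $\mu$ is not SRB, $k<\dim E^u$. An invariant subgroup $K^\circ\subset K$ with $\xi^{K^\circ}=\eta$ is Haar with the same orbit, so
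\begin{equation}\label{minimal}
K^\circ\subset K\ \text{ and }\ \xi^{K^\circ}=\eta\quad\Longrightarrow\quad K^\circ=K .
\end{equation}

\subsection{The leafwise measure determines the leaf}

Let $\widehat K$ be the normalizer of $K$ in $N$, and let $m_{K_o}$ be a Haar measure of $K_o$. Define, up to a scalar, a Radon measure on $N$ by
$$S(x)=\int g(x,y)_*m_{K_o}\,d\mu_x^{\widehat K}(y).$$
It is equivariant, and the identity is in its support. If $g(x,y)\in\widehat K$, then
\begin{equation}\label{translate}
S(y)\propto g(x,y)^{-1}_*S(x).
\end{equation}
Since $K$ is Haar, $S(x)$ is an integral of Haar measures on cosets $gK=Kg$, $g\in\widehat K$. So it is left $K$-invariant, and $S$ is $\eta$-measurable.

\begin{lemma}\label{stab}
$S\vee\xi^{\widehat K}=\eta$.
\end{lemma}

\begin{proof}
By \eqref{translate} it suffices to show that the closed group $K'_x=\{g\in\widehat K:g_*S(x)\propto S(x)\}$ equals $K$. It is equivariant, and $f^{-1}$ contracts $N$. By recurrence, $K'_x$ has no second component at a finite distance from the identity, and the proportionality character is trivial. So $K'\supset K$ is an invariant subgroup which preserves $S(x)$.

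Since $K'$ depends only on the leaf, \eqref{translate} shows that $S(x)$ is carried by the normalizer of $K'$. Its conditionals on the cosets $gK'=K'g$ are therefore Haar measures. This means that $y\mapsto g(x,y)K_o$ sends $\mu^{K'}_x$ to the invariant measure on $K'/K_o$. The image of that measure in $K'o$ is locally finite, so $K'_o=K_o$ and $K'$ is Haar. By the maximality of $k$, $K'=K$.
\end{proof}

\begin{prop}\label{determines}
$S\vee\xi=\eta$.
\end{prop}

\begin{proof}
Otherwise, take an invariant subgroup $J\supset K$ of minimal dimension such that the admissible partition $\alpha:=S\vee\xi^J\le\eta$ differs from $\eta$. Fix $R$. For $n\ge1$, let $y_1,\dots,y_R$ be independent copies of $x$ given $\alpha_n$, and let $Z=(\eta(y_j))_j$.

\step1 We show that $I(Z;x|\eta)=o(n)$.

As $J$ is nilpotent and $J\neq K$, we have $K[J,J]\ne J$. So there is an invariant subgroup $J'$ with $K[J,J]\subset J'\subsetneq J$, such that $J/J'$ has a single exponent $w>0$. On an $\alpha$-leaf, the coset $a(x)=\sigma_xJ'$ varies in a fixed affine space directed by $J/J'$, and the dynamics is affine on these spaces. By the minimality of $J$, $\alpha\vee a=\eta$.

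Choose an $\alpha$-measurable origin in each of these spaces. Pull back the origin at $f^nx$, and round it to a grid of mesh $e^{-wn}$ in the ball of radius $e^n$ about the origin at $x$. The result $\widehat a$ is $\alpha_n$-measurable, takes $e^{O(n)}$ values on each atom of $\alpha$, and satisfies $|\widehat a-a(x)|\le e^{-wn+o(n)}$ with probability tending to one. Hence $H(\widehat a|\eta)=o(n)$, and $H(\xi_n|\eta,\widehat a)\ge nh(\eta)-o(n)$.

For $t\le(1-\epsilon)n$, the pair $(\alpha_t,\widehat a)$ determines $a(f^tx)$ up to an error which tends to zero in probability. By (I1),
$$H(\xi_n|\alpha,\widehat a)=\sum_{t<n}H(\xi_{t+1}|\alpha_t,\widehat a)\le nh(\eta)+o(n).$$
So $I(\eta;\alpha_n|\alpha,\widehat a)=o(n)$. By (I3),
$$I(Z;x|\eta)\le H(\widehat a|\eta)+I(Z;\alpha_n|\alpha,\widehat a)\le o(n)+R\,I(\eta;\alpha_n|\alpha,\widehat a)=o(n).$$

\step2 We show that $g(x,y)\in\widehat K$ for a.e.\ $y\in\alpha(x)$. By Lemma \ref{stab} this gives $\alpha=\eta$, a contradiction.

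The coset $\sigma_yK\subset\mathrm{Hom}(V,\mathcal A)$ depends only on $\eta(y)$. It is determined by the space of polynomials of degree at most $\dim V$ which vanish on it. The top exterior power of this space is a line $e(y)$ in a $\xi$-bundle $\W_0$, on which $GL(\mathcal A)$ acts. Let $\W_x\subset\W_0$ be the essential span of the lines $e(y)$, $y\in\alpha(x)$. We have $\W_{fx}\subset f_*\W_x$, with equality by recurrence of the dimension.

Let $\W^{\le b}$ be the sum of the Oseledets spaces of $\W$ with exponent at most $b$, and take $R=\dim\W^{\le b}$. Set $\ell_t=f_*^t(e(y_1)\wedge\dots\wedge e(y_R))$, or $\partial$ if the product vanishes. The law of $(f^nx,f^ny_1,\dots,f^ny_R)$ does not depend on $n$, and with positive probability the lines $e(f^ny_j)$ span a complement of $\W^{>b}$. On this event, $\ell_t$ approaches $\wedge^R\W^{\le b}_{f^tx}$ as $n-t\to\infty$. So the limit measure of Lemma \ref{ustate}, applied to $\eta$, charges the graph of $\wedge^R\W^{\le b}$. By that lemma and ergodicity, $\W^{\le b}$ is constant on $\eta$-leaves. The same is true of $\W^{\ge b}=\W\cap\W_0^{\ge b}$, hence of the Oseledets spaces $\W^b$.

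For $x'\in\eta(x)$, the map $u=\sigma_{x'}\sigma_x^{-1}$ sends the Oseledets splitting of $\W_0$ at $x$ to the one at $x'$, and $(u-1)\W_0^{\ge b}\subset\W_0^{>b}$. If $v\in\W^b$, then $v$ and $uv$ both lie in the Oseledets space of exponent $b$ at $x'$, so $uv=v$. Thus $g(x,x')$ belongs to the invariant subgroup
$$K^\circ=\{g\in K:\sigma_xg\sigma_x^{-1}\text{ acts trivially on }\W_x\}.$$
By \eqref{minimal}, $K^\circ=K$. So $\sigma_xK\sigma_x^{-1}$ fixes $e(y)$ for a.e.\ $y\in\alpha(x)$, that is, $Kg(x,y)K=g(x,y)K$.
\end{proof}

\section{Entropy of long leaves}\label{sec:ent}

\begin{prop}[Main estimate]\label{long}
For every finite partition $P$, we have $I(\eta;P_0^T|\eta_{-T})=o(T)$.
\end{prop}

\begin{proof}
Fix $\epsilon>0$. Since $\xi$ is generating, it suffices to prove the bound $C\epsilon T+o(T)$ for finite $P\le\xi_1$ with $H(\xi_1|\xi\vee P)<\epsilon$, where $C$ depends only on $V$. For such $P$ and all $L$,
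\begin{equation}\label{lower}
H(P_0^L|\xi)\ge L(h-\epsilon),\qquad H(P_0^L|\eta)\ge L(h(\eta)-\epsilon).
\end{equation}
By invariance, it is then enough to show that
\begin{equation}\label{goal}
H(P_T^{2T}|\eta)\le T(h(\eta)+C\epsilon)+o(T).
\end{equation}

Read $S$ in $\xi$-measurable orthonormal bases of the spaces $V^w$, and normalize it by a fixed bump function at the identity. It takes values in a separable metric space, on which $G=\prod_wGL(V^w)$ acts continuously. We have $S\circ f^t=z^tb_tS$, where $z=(e^w)_w$ is central, $b_t$ is a $\xi_t$-measurable cocycle, and $\log|b_t|=o(t)$ a.e.\ and in $L^1$. Here $|b|=\max(\|b\|,\|b^{-1}\|)$.

\step1 Let $u$ be independent of $x$ and Haar-uniform in the ball of radius $e^{-\epsilon L}$ about the identity of $G$. The pair $(\xi_t,uS)$ determines $(b_tub_t^{-1})(S\circ f^t)$. As $L\to\infty$, $\max_{t\le L}\|b_tub_t^{-1}-1\|\to0$ in probability. By (I1) and Proposition \ref{determines}, $H(\xi_L|\xi,uS)\le L(h(\eta)+\epsilon)$ for large $L$. Fix such an $L$, and a finite partition $Q\le\xi$ with
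\begin{equation}\label{block}
H(P_0^L|Q,uS)\le L(h(\eta)+2\epsilon).
\end{equation}

\step2 Let $t_j=T+jL$ for $0\le j<m=\lceil T/L\rceil$. Let $u_j$ be independent copies of $u$, and set $g_j=u_jb_{t_j}$, $\mathbf g=(g_j)_j$, $g_{-1}=1$. The group $G$ is unimodular, and has a probability density $q(g)$ proportional to a negative power of $|g|$. The information $I(x;\mathbf g)$ is at most the mean relative entropy of the law of $\mathbf g$ given $x$, with respect to the density $\prod_jq(g_jg_{j-1}^{-1})$. So, if $L$ is large,
$$I(x;\mathbf g)\le Cm\big(\epsilon L+\mathbb E\log|b_L|+1\big)+C\,\mathbb E\log|b_T|\le C'\epsilon T+o(T).$$

\step3 Let $\mathsf N_j=f^{-t_j}(Q\vee P_0^L)$ and $\mathsf N=\bigvee_{j<m}\mathsf N_j$. Then $H(\mathsf N)\le Th+o(T)$. The pair $(\eta,\mathbf g)$ determines each $u_j(S\circ f^{t_j})$, while $\mathsf N_0,\dots,\mathsf N_{j-1}$ and $f^{-t_j}Q$ are $\xi_{t_j}$-measurable. By the chain rule, \eqref{lower} and \eqref{block},
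$$I(\mathsf N;\eta,\mathbf g)\ge m\big(H(P_0^L|\xi)-H(P_0^L|Q,uS)\big)\ge mL(h-h(\eta)-3\epsilon).$$
Since $H(P_T^{2T}|\eta)\le H(\mathsf N)-I(\mathsf N;\eta,\mathbf g)+I(x;\mathbf g)$, we obtain \eqref{goal}.
\end{proof}

\section{Flatness of long leaves}\label{sec:flat}

\subsection{The algebraic dimension of a long leaf}

Let $t$ be uniform in $\{0,\dots,T\}$ and independent of $x$. The {\em long leaf} is the random variable $\Xi=(t,\eta_{-t}(x))$. Apply Proposition \ref{long} to a countable dense set of finite partitions. We obtain integers $s=s(T)\to\infty$, with $s=o(T)$, such that for every partition $P$ of finite entropy and every $L$,
\begin{equation}\label{indep}
I(\eta;P_0^{Ls}|\Xi)=o(s).
\end{equation}

The {\em shift by $\tau$} replaces $x$ by $f^\tau x$ and $t$ by $t+\tau$. We denote it by a superscript. The variable $\Xi^\tau$ is a function of $\Xi$. If $\tau=O(s)$, the shift changes the law of $(x,\Xi)$ by $o(1)$ in total variation.

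We work in a fixed finite atlas. The complexity of a semialgebraic set is a bound for the number and the degrees of the polynomials defining it.

\begin{definition}
Consider families of at most $e^{As}$ semialgebraic sets of dimension at most $D$, which depend only on $T$ and $\Xi$, and whose complexity is bounded as $T\to\infty$. Let $\pi_D(A,B)$ be the supremum, over such families, of
$$\limsup_{T\to\infty}\ \Pr\big(x\text{ is within }e^{-Bs}\text{ of a member of the family}\big).$$
Set $\pi_D=\sup_A\inf_B\pi_D(A,B)$.
\end{definition}

We have $\pi_{-1}=0$ and $\pi_d=1$. Fix the least $D$ with $\pi:=\pi_D>0$. Then for all $A$ and $\gamma>0$, every large enough $B$ satisfies
\begin{equation}\label{star}
\pi_{D-1}(A,B)<\gamma\qquad\text{and}\qquad\pi_D(A,B)<\pi+\gamma .
\end{equation}

An {\em $(A,B)$-graph} is the graph of a semialgebraic map $\phi$, of complexity bounded as $T\to\infty$, over a cube of side at least $e^{-As}$ in a coordinate $D$-plane, with $\|d\phi\|\le C_d$ and $\|d^j\phi\|\le e^{(j-1)As}$ for $2\le j\le B$. We say that $x$ {\em lies on} it if $x$ is within $e^{-Bs}$ of the part over the middle half of the cube.

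\begin{lemma}\label{graphs}
For every $\gamma>0$ there is an integer $A\geq1$ with the following property. For every $B$, there are arbitrarily large $T$, and families of at most $e^{As}$ $(A,B)$-graphs depending only on $\Xi$, such that $x$ lies on one of them with probability greater than $\pi-\gamma$.
\end{lemma}

\begin{proof}
Choose $A_0$ with $\inf_B\pi_D(A_0,B)>\pi-\gamma/2$, and then $A_1$ with $\pi_{D-1}(A_0,A_1)<\gamma/2$. We may assume that $B$ is large. Take a family of sets $X$ which nearly realizes $\pi_D(A_0,B)$, and the sets $X'$ of Lemma \ref{strat}. With probability greater than $\pi-\gamma$, the point $x$ is within $e^{-Bs}$ of some $X$ and at distance at least $e^{-A_1s}$ from $X'$. Restrict the graphs of that lemma to an overlapping grid of cubes of side $e^{-(A_1+1)s}$. Any $A\ge A_0+d(A_1+1)+1$ will do.
\end{proof}

Let $\mathsf E$ be the event of Lemma \ref{graphs}. On $\mathsf E$, let $\Sigma$ be the first graph on which $x$ lies, and $\Pi$ its tangent plane over $x$. In the next two lemmas $\gamma$ and $A$ are fixed, $B$ is large, and then $T$ is large.

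\begin{lemma}[Invariance]\label{inv}
Fix $L$. If $B$ is large, then for every $0\le\tau\le Ls$, with probability greater than $\pi-5\gamma$, both $\mathsf E$ and $\mathsf E^\tau$ hold and $\angle(\Pi,df^{-\tau}\Pi^\tau)\le e^{-L^2s}$.
\end{lemma}

\begin{proof}
Write a graph of the shifted family as $\{z''=\phi(z')\}$, and let $G=(z''-\phi(z'))\circ f^\tau$. There is $A'$, depending only on $A$, $L$ and $f$, such that $\|d^jG\|\le e^{jA's}$ for $j\le B$, and the singular values of $dG$ are at least $e^{-A's}$. On each cube of a grid of side $e^{-(A'+1)s}$, replace $G$ by its Taylor polynomial $\widetilde G$ of degree $B-1$. The number of these polynomials is $e^{O(s)}$, with a constant independent of $B$, and they depend only on $\Xi$.

On $\mathsf E^\tau$ we have $|\widetilde G(x)|\le e^{-(B-A'-1)s}$. By the implicit function theorem, $x$ is within $e^{-Bs/2}$ of the regular part of $\{\widetilde G=0\}$, which has dimension $D$. So $\Pr(\mathsf E\cup\mathsf E^\tau)<\pi+\gamma$ by \eqref{star}, and $\Pr(\mathsf E\cap\mathsf E^\tau)>\pi-4\gamma$.

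If the angle exceeds $e^{-L^2s}$, some component of $\widetilde G|_\Sigma$ has gradient at least $e^{-(L^2+A'+1)s}$ over $x$. Then $x$ is within $e^{-Bs/2}$ of its regular zero set, which has dimension $D-1$. By \eqref{star} this has probability less than $\gamma$.
\end{proof}

\subsection{The auxiliary polynomial}

\begin{lemma}[Direction]\label{direction}
If $B$ is large, then with probability at least $1-2\gamma$, either $\mathsf E$ fails or every unit vector of $\Pi$ is within $\gamma$ of $T_x\K\oplus E^{cs}(x)$.
\end{lemma}

\begin{proof}
Let $\rho=e^{-(2A+4)s}$ and $A'=A+d(2A+4)+2$, and choose $B'$ with $\pi_{D-1}(A',B')<\gamma$. Fix an integer $r>A+5$ such that
$$m:=\lceil d\,r^{1-1/d}\rceil\quad\text{satisfies}\quad (r-1)/(m+1)>B',$$
and take $B>A+r(A+4)$.

Let $\Omega$ be a compact Pesin block on which the Oseledets spaces are continuous, and on which the size and the $C^r$ geometry of the disks carrying the atoms of $\eta$, and the densities of the conditionals, are bounded. We let $\mu(\Omega)\to1$ so slowly as $T\to\infty$ that all constants depending on $\Omega$ are $e^{o(s)}$. We say that an event is {\em likely} if its probability tends to one.

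Let $\CC$ be a partition into cubes of side $\rho$, and let $\Delta$ be the atom of $\eta\vee\CC$ containing $x$. It is likely that $\Delta$ lies in the disk $\K_\rho\subset\K(x)$ of radius $C\rho$ about $x$, and that its conditional measure has density at most $\rho^{-k}e^{o(s)}$.

\step1 {\em The whole disk is close to $\Sigma$.} Magnify the chart by $e^{As}$. Then $\Sigma$ has bounded $C^r$ geometry, and $\K_\rho$ has radius $C\delta$, where $\delta=e^{-(A+4)s}$. There are at most $e^{As}$ graphs. So on $\mathsf E$ it is likely that a proportion at least $e^{-(A+2)s}$ of $\K_\rho$ lies on $\Sigma$. On this part the function $z''-\phi(z')$ is at most $\delta^r$. On $\K_\rho$, it is within $\delta^re^{o(s)}$ of a polynomial of degree less than $r$. By the Remez inequality \eqref{remez}, it is at most $e^{-2rs+o(s)}$ on $\K_\rho$. Thus $\K_\rho$ is within $e^{-rs}$ of $\Sigma$, and $T_x\K$ makes an angle at most $e^{-s}$ with $\Pi$.

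\step2 {\em Center-stable disks.} Take $C^r$ Lyapunov charts, and extend the maps between them to small perturbations of their linear parts. For $y\in\Omega$, the center-stable manifold theorem \cite{HPS} gives a small $C^r$ disk $\mathcal F_y$ tangent to $E^{cs}(y)$, with uniform bounds. A point which follows $y$ in the charts for $n$ iterates is exponentially close in $n$ to $\mathcal F_y$, at a rate depending only on the exponents.

By Ma\~n\'e's lemma \cite{Ma}, there is an arbitrarily fine partition $P$ of finite entropy such that each point of $P(y)$, $y\in\Omega$, follows $y$ in the charts until $y$ returns to $\Omega$. Let $W=P_0^{Ls}$, with $L$ large depending on $r$ and $A$. In each atom of $W$ which meets $\Omega$, choose a point $y\in\Omega$, if possible one which returns to $\Omega$ between the times $Ls/2$ and $Ls$, and set $\mathcal F(W)=\mathcal F_y$. It is likely that $x$ is within $e^{-(r+A)s}$ of $\mathcal F(W)$. By taking $P$ fine, we make the tangent space there as close to $E^{cs}(x)$ as we wish in terms of $\Omega$. Since $\Omega$ grows slowly, \eqref{indep} remains valid for $W$.

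We claim that
\begin{equation}\label{cell}
I(\eta;W|\Xi,\CC)=I(\eta;W|\Xi)+I(W;\CC|\Xi,\eta)-I(W;\CC|\Xi)=o(s).
\end{equation}
The first term is $o(s)$. The second is at most $H(\CC|\eta)\le k\log(1/\rho)+o(s)$. For the third, call a cube {\em good} if, given $\Xi$, at least half of its mass is in $\Omega$. It is likely that $\CC(x)$ is good and within $\rho$ of $\mathcal F(W)$. But any fixed disk $\mathcal F_y$ is transverse to $E^u\supset T\K$ at the nearby points of $\Omega$. So, given $\Xi$, the good cubes within $\rho$ of it have total mass at most $\rho^ke^{o(s)}$. By (I2), $I(W;\CC|\Xi)\ge k\log(1/\rho)-o(s)$. This proves \eqref{cell}.

Let $R\le r^k$ be the dimension of the space of polynomials of degree less than $r$ in $k$ variables. Let $x_1,\dots,x_R$ be independent copies of $x$ given $(\Xi,\Delta)$, and let $Z=(W(x_j))_j$. By \eqref{cell} and (I3),
\begin{equation}\label{cheap}
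I(Z;x|\Xi,\CC)=o(s).
\end{equation}

\step3 {\em The polynomial.} Suppose that the conclusion of the lemma fails at $x$, and that the likely events above hold for $x,x_1,\dots,x_R$. By Step 1, the projection of $\Pi$ to $T\M/E^{cs}$ has $k+1$ singular values bounded below in terms of $\gamma$ and $\Omega$. So $k+1$ linear combinations of the equations of $\mathcal F(W(x_j))$ are independent on $\Sigma$ near $\CC(x)$. In the magnified chart they define a submanifold $Y_j\subset\Sigma$ of dimension $D-k-1$, with $C^r$ geometry $e^{o(s)}$, and $\dist(x_j,Y_j)\le e^{-rs+o(s)}$. We may choose $Y_j$, and a point of it within $C\delta$ of $\CC(x)$, as functions of $(\Sigma,\CC,Z)$.

We look for a polynomial $Q(z')$ of degree at most $m$ whose restriction to each $Y_j$ vanishes to order $r$ at the chosen point. This imposes at most $Rr^{D-k-1}\le r^{D-1}$ linear conditions on a space of dimension greater than $(m/D)^D\ge r^{D-1}$. So there is a solution, which we normalize to have supremum one on the unit ball about the cube. Then $|Q(x_j)|\le e^{-rs+o(s)}$.

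On $\K_\rho$, the function $Q$ is within $e^{-rs}$ of a polynomial of degree less than $r$. Rescale $\K_\rho$ to unit size. By the density bound and \eqref{remez}, it is likely that the interpolation determinant of $x_1,\dots,x_R$ is at least $e^{-s/2}$. Hence $|Q(x)|\le e^{-(r-1)s}$. By Lemma \ref{zeros}, $x$ is within $e^{-B's}$ of a semialgebraic set $X(\Sigma,\CC,Z)\subset\Sigma$ of dimension at most $D-1$ and of bounded complexity. When the construction is impossible, set $X=\varnothing$.

\step4 {\em Counting.} Say that $Z$ {\em catches} $x$ if $x$ is within $e^{-B's}$ of $X(\Sigma',\CC,Z)$ for some graph $\Sigma'$ of the family. Let $q(x)$ be the probability that a copy of $Z$, independent of $x$ given $(\Xi,\CC)$, catches $x$. By \eqref{cheap} and (I2), the probability that $Z$ catches $x$ while $q(x)<e^{-s/2}$ tends to zero. For each $(\Xi,\CC)$, draw $\lceil e^s\rceil$ independent copies of $Z$. We get a family of at most $e^{A's}$ sets of dimension at most $D-1$. For a suitable draw, it comes within $e^{-B's}$ of $x$ whenever the conclusion fails, up to probability $o(1)$. As $\pi_{D-1}(A',B')<\gamma$, we are done.
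\end{proof}

\section{The invariant subbundle}\label{sec:U}

In this section we prove Theorem \ref{obstruction}. Let $F=T\K\oplus E^{cs}$. Let $U_x$ be the space of values at $x$ of the $C^\infty$ vector fields along $W^i(x)$ which belong to $F$ Lebesgue almost everywhere. This is an invariant measurable subbundle, and $T\K\subset U\subset F$. In particular $U\cap E^u=T\K\ne E^u$. Along a leaf, $\dim U$ is lower semicontinuous and a.e.\ constant. So $U$ is smooth near a.e.\ point, and by recurrence it is smooth on the whole leaf.

Let $\Lambda^-\ge0$ be minus the sum of the negative exponents on $U$. It remains to show that $\Lambda^-\ge\Lambda(T\K)$.

For $j\ge1$, apply \S\ref{sec:flat} with $\gamma=1/j$, $L=j^2A$, and large $B\ge L^2$ and $T$. Put $n=jAs$, and let $j\to\infty$. There are $e^{o(n)}$ graphs, and their derivatives of any fixed order are at most $e^{o(n)}$. Moreover $\Pr(\mathsf E)\to\pi$, and $\Pr(\mathsf E\triangle\mathsf E^\tau)\to0$ uniformly in $\tau\le jn$. The distance from $x$ to $\Sigma$, and the angle in Lemma \ref{inv}, are at most $e^{-j^2n}$.

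\begin{lemma}\label{inU}
Let $\tau$ be uniform in $[0,n)$. On $\mathsf E$, the largest distance from a unit vector of $df^\tau\Pi$ to $U_{f^\tau x}$ tends to zero in probability.
\end{lemma}

\begin{proof}
Fix $\theta>0$, then a large $r$, and let $\V$ be the $\zeta$-bundle of Lemma \ref{sections}. Let $\omega$ be the unit $D$-vector field tangent to the vertical translates of $\Sigma$. Choose a typical point of $\zeta_{\lceil\theta n\rceil}(x)$, and choose $v\in\V_x$ with the same $r$-jet there as $\omega|_{W^i}$, both as functions of this atom and of $\Sigma$. With probability tending to one on $\mathsf E$, we have $|v(x)-\omega(x)|\le e^{-r\theta\lambda_in/2}$. If $r$ is large, the direction of $(f_*^\tau v)(f^\tau x)$ is then exponentially close to $df^\tau\Pi$ for all $\tau\le n$.

Set $\ell_\tau=[f^\tau_*v]$ if $\tau\ge\theta n$ and $v$ is defined, and $\ell_\tau=\partial$ otherwise. With $Z=(\Xi,\Sigma)$ we have $I(Z;x|\zeta)=o(n)$, so Lemma \ref{ustate} applies. Let $\widehat\mu$ be a limit measure. By Lemmas \ref{inv} and \ref{direction}, $\widehat\mu$-a.e.\ $(x,[v])$ satisfies $v(x)\in\wedge^DF$. By Lemma \ref{ustate}(2), this holds at a.e.\ point of $W^i(x)$. Contracting $v$ with smooth $(D-1)$-forms gives smooth vector fields in $F$. Hence $v(x)\in\wedge^DU_x$.

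A non-zero element of $\V_x$ vanishes only on a null set, since otherwise it would be flat at a typical density point. By Lemma \ref{ustate}(1), $v(x)\ne0$ almost surely. So the direction of $v(x)$ is continuous in $[v]$ at $\widehat\mu$-a.e.\ point. This proves the claim for $\tau\ge\theta n$, and $\theta$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{obstruction}]
For a subspace $\Pi'$ set $\psi_n(\Pi')=\max_{l\ge0}\log\|\wedge^ldf^{-n}|_{\Pi'}\|$. This function is subadditive in $n$, and continuous and monotone in $\Pi'$. Cut $[0,n]$ into blocks of a large fixed length, and use Lemmas \ref{inU} and \ref{inv} and the ergodic theorem. We get that, with probability tending to $\pi$, the event $\mathsf E^n$ holds and
\begin{equation}\label{ruelle}
\psi_n(\Pi^n)\le n\Lambda^-+o(n).
\end{equation}

Fix $m$. With probability tending to $\pi$, this holds together with its shifts by $n,\dots,(m-1)n$. Consider cubes of side $\delta=e^{-bn}$, where $b$ depends only on $f$ and is so large that the non-linearity of $f^{\pm n}$ is negligible at scale $\delta$. The {\em itinerary} of $x$ is the sequence of cubes containing $x,f^nx,\dots,f^{mn}x$.

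Given $\Xi$, we count the itineraries of these points backwards. There are $O(e^{bdn})$ choices for the last cube. Given the cube at time $an$, there are $e^{o(n)}$ choices for the graph $\Sigma^{an}$. The points of the cube which lie on this graph are within $\delta^2e^{o(n)}$ of an affine plane. By \eqref{ruelle}, their preimages under $f^n$ meet at most $e^{n\Lambda^-+o(n)}$ cubes. So there are at most $e^{bdn+mn\Lambda^-+o(n)}$ itineraries.

Discarding a set of probability less than $\pi/2$, we may assume that $x,f^nx,\dots,f^{mn}x$ lie in a fixed block $\Omega$ as in Lemma \ref{direction}, and that the Jacobian of $f^{mn}$ along $\K$ at $x$ is $e^{mn\Lambda(T\K)+o(n)}$. Take two such points in the same atom of $\eta$, with the same itinerary. By induction on $a$, their distance inside $\K$ at time $an$ is $O(\delta)$: it stays below the size of the local leaves for the next $n$ iterates, and is then comparable to the ambient distance. So each itinerary has mass at most $e^{-mn\Lambda(T\K)+o(n)}$ given $\eta$, hence also given $\Xi$.

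The total mass does not tend to zero, so $\Lambda(T\K)\le\Lambda^-+bd/m$. Letting $m\to\infty$ gives $\Lambda(U)=\Lambda(T\K)-\Lambda^-\le0$.
\end{proof}

\section{Proof of Theorem \ref{robust}}\label{sec:pert}

Fix $\chi>0$, $f_0\in\mathrm{PH}^{k_0}$ and $q\ge2$. It suffices to find a non-empty open set of diffeomorphisms, arbitrarily $C^q$-close to $f_0$, which satisfy the conclusion.

\subsection{A condition at a finite scale}

Choose an adapted metric, and a $C^2$-bounded open neighborhood $\mathcal N$ of $f_0$ in which the splitting persists with uniform constants, $\|df^{-1}|_{E^{uu}}\|\le e^{-c}$, and $\|\wedge^pdf^{\pm1}\|\le M$ for all $p$. Fix $0<\delta<c/2$ with $\delta(q+2)(d^2+d)<\chi/(20d)$. We will choose large constants $B,r,R,n$, in this order. Put $\ell=e^{-\delta n}$, and
$$\mathcal N_n=\{f\in\mathcal N:\ \|d^jf\|<\ell^{1-j}\text{ for }2\le j\le r+4\}.$$
Constants below do not depend on $n$ or on $f\in\mathcal N_n$.

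A {\em test pair} consists of polynomial maps $\varpi$ and $\omega\ne0$ of degree less than $r$, from the unit ball $\mathbb B\subset\mathbb R^{k_0}$ to a chart of $\M$ and to some $\wedge^p\mathbb R^d$, whose coefficients lie in $e^{-Bn}\mathbb Z$ and are bounded by a large constant $C_r$. We view $\omega(z)$ as a $p$-vector at $\varpi(z)$. There are at most $e^{C(B,r)n}$ test pairs.

\begin{definition}
A tuple $(z_1,\dots,z_R)\in\mathbb B^R$ is {\em bad} for $f$ and $(\varpi,\omega)$ if, with $x_j=\varpi(z_j)$, for all $j$:
\begin{enumerate}
\item $\dist(f^nx_j,f^tx_l)\ge\sqrt\ell$ whenever $0\le t\le2n$ and $(t,l)\ne(n,j)$;
\item $|\wedge^pdf^{2n}\omega(z_j)|\le e^{-\chi n/3}\,\|\wedge^pd_{f^nx_j}f^n\|\cdot|\wedge^pdf^n\omega(z_j)|$.
\end{enumerate}
Let $\Phi(f)$ be the sum, over all test pairs, of the normalized volume of the set of bad tuples.
\end{definition}

Both conditions are closed, so $\Phi$ is upper semicontinuous.

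\begin{lemma}\label{detect}
If $B$ and $r$ are large, then for every $R$ there is $c_R>0$ such that the following holds for large $n$. If $f\in\mathcal N_n$ violates the conclusion of Theorem \ref{robust}, then $\Phi(f)\ge c_R$.
\end{lemma}

\begin{proof}
Let $\mu$ and $U$ violate it. The leafwise densities of $\mu$ are uniformly log-Lipschitz. Hence, if $x_0$ has law $\mu$ and $x_1$ is uniform in a leaf ball of a given radius at most $\ell$ about $x_0$, then
\begin{equation}\label{density}
\text{the law of $x_1$ has density $1+o(1)$ with respect to $\mu$.}
\end{equation}

\step1 {\em An a priori bound.} In this step we multiply the metric by $1/\ell$, and $B(x,a)$ denotes a ball in the leaf. The derivatives of $f$ up to order $r+4$ are now bounded. By the graph transform \cite{HPS}, the leaves have bounded $C^{r+3}$ geometry. Moreover, with $\rho=e^{-cn/2}$, the derivatives of $f^{-n}$ along leaves, of orders $1$ to $r$, are $O(\rho)$.

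Let $\omega_0$ be the unit section of $\wedge^pU$, defined on each leaf up to sign. Set $\omega_m=f_*^{mn}\omega_0$, and
$$\mathcal R_m(x)=\frac{\|\omega_m\|_{C^r(B(x,1))}}{|\omega_m(x)|},\qquad Z_m(x)=\log^+\frac{\max_{j\le r}\rho^j\sup_{B(x,\rho)}\|d^j\omega_m\|}{|\omega_m(x)|+\rho^r\|\omega_m\|_{C^r(B(x,1))}} .$$
On a ball of radius $2\rho$, compare $\omega_m$ with its Taylor polynomial $Q$ of degree $r-1$. This gives $Z_m\le C+\log(\sup|Q|/|Q|)$ on the concentric ball of radius $\rho$. By \eqref{remez} and \eqref{density}, $\int Z_m\,d\mu\le C$.

By the Leibniz and Fa\`a di Bruno formulas, $\mathcal R_{m+1}\circ f^n\le M^{4n}e^{Z_m}(1+\rho^r\mathcal R_m)$. Therefore
$$\min(\log\mathcal R_m,crn/2)\le\log\mathcal R_m-\log\mathcal R_{m+1}\circ f^n+Z_m+5n\log M .$$
Evaluate at $f^{mn}x$ and average over $m<m_0$. As $\mathcal R_m\ge1$, the telescoping term is at most $\log\mathcal R_0/m_0$, and it may be truncated at $crn/2$. Integrating and letting $m_0\to\infty$, we find $m$ with $\int\min(\log\mathcal R_m,crn/2)\,d\mu\le6n\log M$. For large $r$ this gives
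\begin{equation}\label{apriori}
\mu\big(\mathcal R_m>e^{\sqrt r\,n}\big)\le 6\log M/\sqrt r .
\end{equation}

\step2 {\em Many slow tuples.} Let $G$ be the set where $\|\wedge^pdf^n|_U\|\le e^{-\chi n/2}\|\wedge^pdf^n\|$. The logarithm of the ratio of the second norm to the first lies in $[0,2n\log M]$, and its integral is at least $\chi n$. So $\mu(G)\ge c_0:=\chi/(4\log M)$.

Let $x_0$ have law $\mu$. Let $\varpi(z)=\exp_{x_0}(\ell^2z)$, using the exponential map of the leaf in the original metric. Let $z_1,\dots,z_R$ be uniform in $\mathbb B$, and $x_j=\varpi(z_j)$. By \eqref{density}, for a set of $x_0$ of measure at least $c_0/4$, the conditional probability of $f^nx_1\in G$ is at least $c_0/4$. Choose $r$ so that the bound \eqref{apriori} is less than $c_0/8$. Then, with probability at least $(c_0/8)^{R+1}$, we have $\mathcal R_m(x_0)\le e^{\sqrt r n}$ and $f^nx_j\in G$ for all $j$.

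Condition (1) holds with probability $1-o(1)$, even with $2\sqrt\ell$ in place of $\sqrt\ell$. Indeed, for $t>0$ the map $f^{-t}$ contracts leaves. So the set $\{\dist(x,f^{-t}x)\le2\sqrt\ell\}$ meets each leaf ball of a small fixed radius in a set of diameter $O(\sqrt\ell)$, and has measure $O(\sqrt\ell)$. This handles $l=j$. For $l\ne j$, cover $f^n\varpi(\mathbb B)$ by such balls with bounded multiplicity. Their preimages have size $O(e^{-cn})=o(\ell^2)$. By bounded distortion, $f^nx_j$ falls in a given ball of radius $2\sqrt\ell$ with probability $O(\sqrt\ell)$. There are $O(nR^2)$ conditions in all.

\step3 {\em A test pair.} Normalize $\omega=\omega_m\circ\varpi$ to have supremum one. If $\mathcal R_m(x_0)\le e^{\sqrt rn}$, the $r$-th derivatives of $\varpi$ and $\omega$ are $O(\ell^re^{\sqrt rn})$. Choose $r$ with $\delta r-\sqrt r>B$. Then $(\varpi,\omega)$ is within $O(e^{-Bn})$ of a test pair. By \eqref{remez}, $|\omega(z_j)|\ge e^{-n}$ with probability $1-o(1)$. If $B$ is large in terms of $\mathcal N$, the errors are still negligible after $2n$ iterates, and the tuples of Step 2 are bad for this test pair. Fixing a suitable $x_0$ gives the lemma, with $c_R=\frac12(c_0/8)^{R+1}$.
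\end{proof}

\subsection{A random perturbation}

Let $\{y_\nu\}$ be a maximal $\ell$-separated subset of $\M$. Let $\psi_\nu$ be a bump function at scale $\ell$, equal to one on $B(y_\nu,2\ell)$ and supported in $B(y_\nu,3\ell)$. In a chart set $X_\nu(y)=\psi_\nu(y)\big(a_\nu+b_\nu(y-y_\nu)\big)$. Here the entries of the vectors $a_\nu$ and of the matrices $b_\nu$ are independent, and uniform in $[-\ell^{q+1},\ell^{q+1}]$ and $[-\ell^q,\ell^q]$ respectively. Let
$$\varphi(y)=\exp_y\Big(\sum_\nu X_\nu(y)\Big),\qquad f=\varphi\circ f_0 .$$
For large $n$, $f$ belongs to $\mathcal N_n$ and is $O(\ell)$-close to $f_0$ in the $C^q$ topology.

\begin{lemma}\label{destroy}
If $R$ is large, then $\mathbb E\,\Phi(f)\to0$ as $n\to\infty$.
\end{lemma}

\begin{proof}
Fix a test pair, and a tuple with all $\omega(z_j)\ne0$. Suppose that it is bad. Let $y'_j=f_0(f^nx_j)$, and choose $\nu_j$ with $\dist(y'_j,y_{\nu_j})\le\ell$. There are $O(\ell^{-dR})$ possibilities for $(\nu_j)_j$. Fix one of them, and fix all the parameters with other indices.

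By (1), the $\nu_j$ are distinct, and $X_{\nu_j}$ vanishes near $f_0(f^tx_l)$ for $t\le2n$, $(t,l)\ne(n,j)$. So $y'_j$ and $\omega_j=\wedge^pd(f_0\circ f^n)\,\omega(z_j)$ are already determined. Make the volume-preserving change of variables $(a_{\nu_j},b_{\nu_j})\mapsto(X_{\nu_j}(y'_j),b_{\nu_j})$, and fix the first variable. This determines the rest of the orbit, and the map $\mathsf T_j=\wedge^pd_{f^{n+1}x_j}f^{n-1}$. The matrix $\mathsf A=d_{y'_j}\varphi$ is a uniformly invertible affine function of $b_{\nu_j}$, and (2) implies
$$|\mathsf T_j(\wedge^p\mathsf A)\,\omega_j|\le Ce^{-\chi n/3}\|\mathsf T_j\|\,|\omega_j| .$$
The representation $\wedge^p$ of $GL_d(\mathbb R)$ is irreducible. By compactness, the supremum of the left side over $\|\mathsf A\|\le2$ is at least $C^{-1}\|\mathsf T_j\|\,|\omega_j|$. By \eqref{remez}, the inequality confines $b_{\nu_j}$ to a set of volume $O(e^{-\chi n/(3d)})$.

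Dividing by the volume of the parameter boxes, we see that the tuple is bad with probability at most
$$\big(C\ell^{-(q+2)(d^2+d)}e^{-\chi n/(3d)}\big)^R\le e^{-\chi nR/(4d)} .$$
It suffices to take $R>4d\,C(B,r)/\chi$.
\end{proof}

For large $n$, the set $\{f\in\mathcal N_n:\Phi(f)<c_R\}$ is open, and by Lemma \ref{destroy} it contains maps which are $O(\ell)$-close to $f_0$ in $C^q$. By Lemma \ref{detect} its elements satisfy the conclusion of Theorem \ref{robust}. This completes the proof. \qed

\appendix

\section{Polynomial sections along strong unstable leaves}

The following is a version of the cocycle normal forms of \cite{BEFR}.

\begin{lemma}\label{sections}
For all $D$ and $r$ there is a $\zeta$-bundle $\V$ such that, for a.e.\ $x$, the space $\V_x$ consists of $C^\infty$ sections of $\wedge^DT\M$ along $W^i(x)$, realizes every $r$-jet at $x$, and has no non-zero element which is flat at $x$.
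\end{lemma}

\begin{proof}
The $q$-jets of sections along $W^i$ form a bounded cocycle. Choose $w$ such that all its exponents for $q=r$ exceed $1-w$. Let $\V_x$ be the space of smooth sections $v$ such that, for every $q$ and every compact $\Omega\subset W^i(x)$, the $q$-jets of $f_*^{-n}v$ on $f^{-n}\Omega$ are at most $e^{wn+o(n)}$. This space is equivariant and depends only on the leaf.

Let $M=\|\wedge^Ddf\|$. If the $q$-jet of $v\in\V_x$ at $x$ vanishes, Taylor's formula at $f^{-n}x$ gives $|v|\le M^ne^{(w-(q+1)\lambda_i)n+o(n)}$ on compact sets. So $v=0$ when $q$ is large. Thus $\V_x$ is finite-dimensional and has no non-zero flat element.

An $r$-jet at $x$ lifts, compatibly in $q$, to $q$-jets $p$ in the sum of the Oseledets spaces with exponent greater than $1-w$. Let $v_n$ be the Taylor polynomial at $f^{-n}x$ with jet $f_*^{-n}p$. On the local leaf, $e_n=f_*v_{n+1}-v_n$ has zero $q$-jet, and its $C^{q+1}$ norm is $O(e^{(w-1/2)n})$. On sections with zero $q$-jet, $f_*^j$ multiplies the local $C^{q+1}$ norm by at most $(2Me^{-(q+1)\lambda_i/2})^j$, up to slowly varying constants. For large $q$, the series $v_m+\sum_{n\ge m}f_*^{n-m}e_n$ therefore converges in $C^{q+1}$, with norm $O(e^{wm})$. These sums are the sections $f_*^{-m}v$ for a single $v$ with jet $p$. By the uniqueness argument above, $v$ does not depend on $q$, so $v\in\V_x$.
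\end{proof}

\section{Polynomials and semialgebraic sets}

The Remez inequality \cite{BG} states that if $Q$ is a polynomial of degree at most $r$, $\Omega\subset\mathbb R^k$ is a convex body, and $E\subset\Omega$ has positive volume, then
\begin{equation}\label{remez}
\sup_\Omega|Q|\le\big(4k|\Omega|/|E|\big)^r\sup_E|Q| .
\end{equation}
The next lemma is well known. Its proof uses the monotonicity argument of \cite{Gr}.

\begin{lemma}\label{strat}
Let $X\subset\mathbb R^d$ be semialgebraic of dimension at most $D$, and let $B\ge2$. There is a semialgebraic set $X'$ of dimension less than $D$ such that $X\setminus X'$ is covered by finitely many semialgebraic graphs over open subsets of coordinate $D$-planes, with the following property. If $z\in X$ and $\dist(z,X')\ge\delta$, then the graph $\phi$ through $z$ is defined on the ball of radius $\delta/C$ below $z$, where $\|d\phi\|\le C_d$ and $\|d^j\phi\|\le C\delta^{1-j}$ for $j\le B$. The constant $C$, the number of graphs and all complexities are bounded in terms of $B$ and the complexity of $X$.
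\end{lemma}

\begin{proof}
Fix finitely many directions $e$ such that the $\partial_e^j$ span the derivatives of order $j$, for all $j\le B$. By cell decomposition, outside a set of dimension less than $D$, $X$ is a finite union of graphs of analytic maps with $\|d\phi\|\le C_d$, for which each component of each $\partial_e^j\phi$, $j\le B+1$, has constant sign. Let $X'$ consist of that set and the frontiers of the graphs. By the bound on $d\phi$, the domain contains a ball of radius comparable to $\delta$ below $z$. If $\psi'$ is monotone on $[-a,a]$, then $|\psi'(0)|\le2\sup|\psi|/a$. Apply this successively to the $\partial_e^j\phi$, $j\ge1$, on decreasing balls.
\end{proof}

\begin{lemma}\label{zeros}
Let $Q$ be a polynomial of degree at most $m$ on $\mathbb R^D$, with supremum one on the unit ball. There is an algebraic set $X$ of dimension less than $D$, of complexity bounded in terms of $m$ and $D$, such that for $\epsilon<\epsilon_0(m,D)$, every $z$ in the unit ball with $|Q(z)|\le\epsilon^{m+1}$ is within $m\epsilon$ of $X$.
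\end{lemma}

\begin{proof}
With directions $e$ as above, let $X$ be the union of the zero sets of the non-zero polynomials $\partial_e^aQ$, $a\ge0$. There are $e$ and $j\le m$ with $|\partial_e^jQ(z)|\ge c(m,D)>0$. Let $q(t)=Q(z+te)$ and $m_a=\min_{|t|\le a\epsilon}|q^{(a)}(t)|$. If none of $q,\dots,q^{(j-1)}$ vanishes on $[-m\epsilon,m\epsilon]$, then $m_a\ge\epsilon m_{a+1}$ for $a<j$. So $|Q(z)|\ge\epsilon^jc/2$, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ALOS} S.~Alvarez, M.~Leguil, D.~Obata, B.~Santiago. Rigidity of $u$-Gibbs measures near conservative Anosov diffeomorphisms on $\mathbb T^3$. arXiv:2208.00126.

\bibitem{ACW} A.~Avila, S.~Crovisier, A.~Wilkinson. Minimality of strong foliations of Anosov and partially hyperbolic diffeomorphisms. arXiv:2504.01085.

\bibitem{BP} L.~Barreira, Ya.~Pesin. {\em Nonuniform hyperbolicity}. Cambridge University Press, 2007.

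\bibitem{BB} S.~Ben Ovadia, D.~Burguet. Generalized $u$-Gibbs measures for $C^\infty$ diffeomorphisms. arXiv:2506.18238.

\bibitem{BoP} E.~Bombieri, J.~Pila. The number of integral points on arcs and ovals. {\em Duke Math. J.} 59, 1989.

\bibitem{BDV} C.~Bonatti, L.~D\'iaz, M.~Viana. {\em Dynamics beyond uniform hyperbolicity}. Springer, 2005.

\bibitem{BEFR} A.~Brown, A.~Eskin, S.~Filip, F.~Rodriguez Hertz. Measure rigidity for generalized $u$-Gibbs states and stationary measures via the factorization method. arXiv:2502.14042.

\bibitem{BG} Yu.~Brudnyi, M.~Ganzburg. On an extremal problem for polynomials in $n$ variables. {\em Math. USSR Izv.} 7, 1973.

\bibitem{COP} S.~Crovisier, D.~Obata, M.~Poletti. Uniqueness of $u$-Gibbs measures for hyperbolic skew products on $\mathbb T^4$. arXiv:2209.09151.

\bibitem{EL} A.~Eskin, E.~Lindenstrauss. Random walks on locally homogeneous spaces. Preprint.

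\bibitem{EM} A.~Eskin, M.~Mirzakhani. Invariant and stationary measures for the $SL(2,\mathbb R)$ action on moduli space. {\em Publ. Math. IH\'ES} 127, 2018.

\bibitem{EPZ} A.~Eskin, R.~Potrie, Z.~Zhang. Geometric properties of partially hyperbolic measures and applications to measure rigidity. arXiv:2302.12981.

\bibitem{GMK} A.~Gogolev, I.~Maimon, A.~Kolmogorov. A numerical study of Gibbs $u$-measures for partially hyperbolic diffeomorphisms on $\mathbb T^3$. arXiv:1707.04303.

\bibitem{Gr} M.~Gromov. Entropy, homology and semialgebraic geometry. {\em Ast\'erisque} 145--146, 1987.

\bibitem{HPS} M.~Hirsch, C.~Pugh, M.~Shub. {\em Invariant manifolds}. Lecture Notes in Math. 583, 1977.

\bibitem{Ho} M.~Hochman. On self-similar sets with overlaps and inverse theorems for entropy. {\em Ann. of Math.} 180, 2014.

\bibitem{KS} B.~Kalinin, V.~Sadovskaya. Normal forms for non-uniform contractions. {\em J. Mod. Dyn.} 11, 2017.

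\bibitem{KSp} A.~Katok, R.~Spatzier. Invariant measures for higher-rank hyperbolic abelian actions. {\em Ergodic Theory Dynam. Systems} 16, 1996.

\bibitem{Ka} A.~Katz. Measure rigidity of Anosov flows via the factorization method. {\em Geom. Funct. Anal.} 33, 2023.

\bibitem{Le} F.~Ledrappier. Positivity of the exponent for stationary sequences of matrices. In {\em Lyapunov exponents}, Lecture Notes in Math. 1186, 1986.

\bibitem{LY} F.~Ledrappier, L.-S.~Young. The metric entropy of diffeomorphisms I. {\em Ann. of Math.} 122, 1985.

\bibitem{LXZ} M.~Leguil, D.~Xu, J.~Zhang. Extremal distributions of partially hyperbolic systems: the Lipschitz threshold. arXiv:2604.01100.

\bibitem{Ma} R.~Ma\~n\'e. A proof of Pesin's formula. {\em Ergodic Theory Dynam. Systems} 1, 1981.

\bibitem{PS} Ya.~Pesin, Ya.~Sinai. Gibbs measures for partially hyperbolic attractors. {\em Ergodic Theory Dynam. Systems} 2, 1982.

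\bibitem{Ts} M.~Tsujii. Physical measures for partially hyperbolic surface endomorphisms. {\em Acta Math.} 194, 2005.

\bibitem{TZ} M.~Tsujii, Z.~Zhang. Smooth mixing Anosov flows in dimension three are exponentially mixing. {\em Ann. of Math.} 197, 2023.

\bibitem{TZ2} M.~Tsujii, Z.~Zhang. Perturbation of the time-1 map of a generic volume-preserving 3-dimensional Anosov flow. arXiv:2604.18891.

\end{thebibliography}

\end{document}
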